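\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=.95in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\e{\varepsilon}\def\R{\mathbb R}\def\p{\partial}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cH{\mathcal H}\def\cU{\mathcal U}
\def\cT{\mathcal T}\def\cN{\mathcal N}\def\cV{\mathcal V}
\def\bh{\mathbf h}\def\bp{\mathbf p}\def\ff{\mathbf f}\def\bB{\mathbf B}
\def\bP{\mathbf P}\def\bE{\mathbf E}\def\bF{\mathbf F}\def\bW{\mathbf W}
\def\sA{\mathsf A}\def\sN{\mathsf N}\def\sX{\mathsf X}\def\fa{\mathfrak a}
\def\jx{\langle x\rangle}\def\jxi{\langle\xi\rangle}\def\jy{\langle y\rangle}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}\def\sgn{\operatorname{sgn}}

\begin{document}
\title[Quadratic Klein--Gordon with a zero energy resonance]{Quadratic Klein--Gordon equations with\\ a zero energy resonance in one dimension}
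\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study small solutions of $u_{tt}-u_{xx}+V(x)u+u=a(x)u^2$ when the potential has a zero energy resonance and no bound states, and $a$ is not localized. Germain and Pusateri proved decay at the rate $t^{-1/2}$ under hypotheses which force the distorted Fourier transform of the solution to vanish at zero. We obtain this rate, for all times, without those hypotheses, together with modified scattering away from three rays.

In particular, the logarithmic slowdown known for localized $a$ does not persist. It is arrested by the long-range nonlinearity, at an amplitude which does not tend to zero with the data and which we compute. The proof combines a weighted estimate at the critical growth rate, a damping effect at zero frequency, and the Lax pair of the cubic Schr\"odinger equation.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
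\tableofcontents

\section{Introduction}

\subsection{The model and motivation}
This paper is about the large time behavior of small real solutions of
\begin{equation}\tag{KG}\label{KG}
\p_t^2u+(H+1)u=a(x)u^2,\qquad H=-\p_x^2+V(x),\qquad (u,u_t)(0)=(u_0,u_1).
\end{equation}
Here $V$ and $a'$ are real Schwartz functions, $H$ has no bound states, and $\ell_\pm:=a(\pm\infty)$. Equations of this type describe perturbations of kinks, where typically $\ell_\pm\neq0$. The potential is \emph{exceptional} if $H\varphi=0$ has a bounded solution $\varphi\not\equiv0$, and \emph{generic} otherwise. The potential $V=0$ is exceptional.

In the exceptional case solutions decay only like $t^{-1/2}$ near $x=0$. The nonlinearity then contains a localized source of size $t^{-1}$ and time frequency $2$. This source emits waves of frequency $\pm\sqrt3$, which accumulate along the rays $x=\pm vt$, where $v:=\sqrt3/2$.

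\subsection{Previous results}
For $V=0$ and constant $a$, sharp decay and modified scattering are due to Delort \cite{De}. Germain and Pusateri \cite{GP} proved them for \eqref{KG} when $V$ is generic, and when $V$ is exceptional but parity assumptions on $V$, $a$ and the data make $u$ orthogonal to $\varphi$; see also \cite{GPZ}. In those cases the source described above is absent.

When the source is present and $\ell_+=\ell_-=0$, Lindblad, L\"uhrmann and Soffer \cite{LLS} (for $V=0$) and Lindblad, L\"uhrmann, Schlag and Soffer \cite{LLSS} showed that $u$ has size $\e^2t^{-1/2}\log t$ on $x=\pm vt$. The case of non-localized $a$ and general data is left open in \cite{GP}, even for $V=0$. Remark (v) after \cite[Theorem 1.1]{LLSS} expresses the expectation that the same slowdown occurs there.

Other results with both a resonance and a long-range nonlinearity either rely on special structure, as for the sine-Gordon kink \cite{LS1,CL}, or hold on exponentially long time intervals. See \cite{LS2,PP} for the soliton of the cubic Klein--Gordon equation, and \cite{Po} for the cubic Schr\"odinger equation with a general exceptional potential.

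\subsection{Main results}
Let $V$ be exceptional. Since $H\ge0$, we may take $\varphi>0$. Then $\varphi'$ is Schwartz and $\varphi_\pm:=\varphi(\pm\infty)>0$. We write $\rho=\sqrt{t^2-x^2}$.

\begin{thm}\label{main}
There are absolute constants $N$ and $c>0$ such that the following holds. Let $V$ be exceptional, $(\ell_+,\ell_-)\ne(0,0)$, and
\begin{equation}\label{data}
\|(u_0,u_1)\|_{H^{N+1}\times H^N}+\|\jx(u_0,u_1)\|_{H^2\times H^1}\le\e\le\e_0(V,a).
\end{equation}
Then the solution of \eqref{KG} is global, and with constants depending on $V$ and $a$:
\begin{itemize}
\item[(i)] \emph{(Pointwise decay)} For all $t\in\R$,
\[
\|(u,u_x,u_t)(t)\|_{L^\infty}\lesssim\min\{1,\ \e+\e^2\log\langle t\rangle\}\,\langle t\rangle^{-1/2}.
\]
\item[(ii)] \emph{(Modified scattering)} If $0<\pm s<1$ and $|s|\ne v$, there is $u_\infty(s)\in\mathbb C$ such that, as $t\to\infty$,
\[
u(t,st)=2\rho^{-1/2}\Re\Big[u_\infty(s)\exp\Big(-i\rho+\tfrac{5i}3\ell_\pm^2|u_\infty(s)|^2\log t\Big)\Big]+O_s(\e t^{-1/2-c}).
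\]
\item[(iii)] \emph{(Damping at zero frequency)} If $|\ell_+|\varphi_+\ne|\ell_-|\varphi_-$, then
\[
|u(t,x)|\lesssim\e\,t^{-1/2}(1+\e^4\log t)^{-1/4}\qquad\text{for } t\ge1,\ |x|\le\sqrt t.
\]
\end{itemize}
\end{thm}

The constant in (i) is not small at very large times. The next result shows that this is a real effect. Let $\psi$ be the outgoing solution of
\[
(H-3)\psi=a\varphi^2,\qquad \psi=-\tfrac13\ell_\pm\varphi_\pm^2+\beta_\pm e^{i\sqrt3|x|}+o(1)\quad(x\to\pm\infty).
\]
This defines $\beta_\pm\in\mathbb C$. Set also
\[
\gamma_0=\frac53\cdot\frac{\ell_+^2\varphi_+^4+\ell_-^2\varphi_-^4}{\varphi_+^2+\varphi_-^2}>0.
\]

\begin{thm}\label{sharp}
In the setting of Theorem \ref{main}, let $u_\e$ have data $\e(f_0,f_1)$, where $(f_0,f_1)$ is fixed, has norm one in \eqref{data}, and $\int\varphi(f_0+if_1)\,dx\neq0$. Then
\[
\lim_{\e\to0}\ \limsup_{t\to\infty}\ t\,|u_\e(t,\pm vt)|^2=\frac{12}{5\pi\ell_\pm^2}\log\Big(1+\frac{5\ell_\pm^2|\beta_\pm|^2}{\gamma_0^2}\Big),
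\]
the right side being defined by continuity if $\ell_\pm=0$. If $\beta_+=\beta_-=0$, then the minimum in Theorem \ref{main}(i) can be replaced by $\e$, for all data satisfying \eqref{data}.
\end{thm}

We add some comments.
\begin{enumerate}
\item \emph{All potentials.} Together with the generic case in \cite{GP}, Theorem \ref{main} gives $t^{-1/2}$ decay for every $V$ without bound states and every non-localized $a$. So in this class the slowdown expected in \cite{LLSS} is only transient.
\item \emph{Sharpness.} A bound $C\e t^{-1/2}$, as in \cite{GP}, holds for all small data exactly when $\beta_+=\beta_-=0$. For $V=0$ and $\varphi=1$ one has $|\beta_\pm|=\frac16|\int e^{\mp i\sqrt3x}a'\,dx|$, so this bound fails for $a=\tanh x$.
\item \emph{Limitations.} The weighted norm in \eqref{data} is that of \cite{GP}, but we use more derivatives than the value $N=4$ needed there. We do not treat bound states, nor the variant of \eqref{KG} with nonlinearity $\sqrt H(au^2)$ which also appears in \cite{GP}.
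\end{enumerate}

\section{Ideas of the proof}

\subsection{Outline}
This subsection is informal. Write $u\approx2\varphi\rho^{-1/2}\Re(we^{-i\rho})$, as in the hyperbolic coordinate method \cite{Kl,De,LiSo}. On spatial scales $\sqrt t$ the amplitude $w$ solves a focusing cubic Schr\"odinger equation in self-similar variables. It becomes large, but it varies slowly.

Slow variation is measured by a Lorentz boost of $u$, adapted to $V$ through a Darboux factorization (compare \cite{LS1}). The boost grows like $t^{1/2}$ in the energy norm, whereas the critical rate is $t^{1/4}$. We subtract an explicit outgoing wave and bound the remainder at the critical rate. Splittings of this kind appear in \cite{LLS,LLSS,DM,CDKP}. Here the outgoing wave must carry the nonlinear phase which it acquires while crossing the rest of the solution. The estimate closes because the linearized flow around a slowly varying $w$ grows slowly, even if $w$ is large. For constant $w$ this flow was studied by Banica and Vega \cite{BV}.

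It remains to bound $w$ along rays. On ordinary rays $|w|$ converges. On $x=0$ we derive an ordinary differential equation whose quintic term has a damping sign. On $x=\pm vt$ we use the Lax pair of \cite{ZS} in the form of Hasimoto's moving frame \cite{Ha}. The emitted waves rotate a unit vector, and $|w|$ is a function of its latitude which is infinite only at the south pole. The logarithmic phase of the source tilts the axis of rotation, so that the south pole is never reached.

\subsection{Notation}
For $|x|<t$ put
\[
s=\frac xt=\tanh z,\quad r=\frac t\rho,\quad \tau=\log t,\quad \zeta=\int_0^s(1-s'^2)^{-3/4}ds',\quad y=\sqrt t\,\zeta .
\]
Let $z_0,\zeta_0$ correspond to $s=v$, where $r=2$, and let $d=\langle\sqrt t(|\zeta|-\zeta_0)\rangle$. We use
\[
D=t\p_t+x\p_x=\rho\p_\rho,\qquad Z=t\p_x+x\p_t,\qquad \cT=\p_t+v\p_x .
\]
Derivatives and norms in $y$ or $\zeta$ are taken at fixed $t$. In the coordinates $(\tau,y)$ we have $D=\p_\tau+\frac y2\p_y$. Moreover
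\begin{equation}\label{Zy}
\p_y=t^{1/2}r^{-3/2}\p_x=\rho^{-1/2}(Z-sD).
\end{equation}
For a pair $\ff=(f_1,f_2)$ we write $|\ff|=|f_1|+|\p_xf_1|+|f_2|$. We set $\cH^j=H^{j+1}\times H^j$ and $\cH=\cH^0$. A \emph{unit window} is an interval of bounded length in $y$.

\subsection{Structure of the paper}
Section \ref{seclin} contains linear estimates, and Section \ref{secdec} the algebraic reductions. The bootstrap is set up in Section \ref{secboot}. The weighted estimates are proved in Sections \ref{secw1} and \ref{secw2}, and the pointwise estimates in Sections \ref{secp1} and \ref{secp2}. Section \ref{secend} concludes. By time reversal we only consider $t\ge0$.

\section{Linear estimates}\label{seclin}

\subsection{Conjugation by the resonance}
Let $h=u/\varphi$, $m=\varphi^2$, $b=m'/m$, $\alpha=a\varphi$, and
\[
L=(\p_x+b)\p_x,\qquad L_1=\p_x(\p_x+b),\qquad L_0=\p_x^2 .
\]
The function $b$ is Schwartz, and \eqref{KG} becomes
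\begin{equation}\label{h}
h_{tt}-Lh+h=\alpha h^2 .
\end{equation}
Set $\cA\ff=(f_2,Lf_1-f_1)$, and define $\cA_1,\cA_0$ in the same way. The operators $-L,-L_1$ are nonnegative and self-adjoint on $L^2(m\,dx)$. We write $\|\cdot\|$ for the energy norm conserved by the group under consideration. It is equivalent to the $L^2$ norm of $|\ff|$.

For $I\subset[T,2T]$, $T\ge1$, and $\cA_*\in\{\cA,\cA_1\}$, define
\begin{gather*}
\|\bF\|_{\sN}=\inf_{\bF=\bF_1+\bF_2}\|\bF_1\|_{L^1_I\cH}+\|t^{1/4}\jx\bF_2\|_{L^2_I\cH},\qquad
\|\ff\|_{\rm loc}=\sup_{x_0}\big\||\ff|\big\|_{L^2(I\times[x_0,x_0+1])},\\
\|\ff\|_{\sX}=\|\ff(\min I)\|+\|(\p_t-\cA_*)\ff\|_{\sN}.
\end{gather*}

\begin{lem}\label{smooth}
We have $\sup_I\|\ff\|\le\|\ff(\min I)\|+C\|(\p_t-\cA_*)\ff\|_\sN$ and $\|\ff\|_{\rm loc}\lesssim T^{1/4}\|\ff\|_\sX$. If $\cA_*=\cA_1$, $R\geq1$, and $\Xi$ is bounded, supported in $|x|\lesssim R$, and satisfies $\int\Xi/m\,dx=0$, then
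\[
\Big\|\int f_j\,\Xi\,dx\Big\|_{L^2(I)}\lesssim R^{3/2}\|\ff\|_\sX,\qquad j=1,2 .
\]
\end{lem}

\begin{proof}
Conjugation by $\varphi$ turns $-L$ and $-L_1$ into Schr\"odinger operators with Schwartz potentials and no bound states. They are therefore diagonalized by distorted plane waves $e,e_1$, which are bounded and have $x$-derivatives $O(\jxi)$; see \cite[Section 3]{GP}. Comparing incoming parts gives $(\p_x+b)e_1=i\xi e$.

For a homogeneous solution, each of $f_1,\p_xf_1,f_2$ at a fixed $x$ is a sum of integrals $\int e^{\pm it\jxi}\mu(\xi)g(\xi)d\xi$, with $|\mu|\lesssim1$ and $\|g\|_2\lesssim\|\ff\|$. By Plancherel, the $L^2_t$ norm of such an integral is at most $C\sup|\mu|(\jxi/|\xi|)^{1/2}\|g\|_2$. For $\lambda\le1$, the part $|\xi|\le\lambda$ is bounded pointwise by $C\lambda^{1/2}\|g\|_2$. Summing dyadically over $|\xi|\ge T^{-1/2}$, we find that the local energy is $O(T^{1/4}\|\ff\|)$ in $L^2(I)$ and $O(T^{1/12}\|\ff\|)$ in $L^3(I)$.

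For $\int f_j\Xi$ we have $|\mu|\lesssim|\int(me_1)\Xi/m|\lesssim R\min(1,R|\xi|)$, because $\p_x(me_1)=O(|\xi|)$. This gives the factor $R^{3/2}$.

The dual of the $L^3$ bound and H\"older's inequality give
\[
\Big\|\int_Ie^{-t\cA_*}\bF\,dt\Big\|\lesssim T^{1/12}\|\jx\bF\|_{L^{3/2}\cH}\lesssim T^{1/4}\|\jx\bF\|_{L^2\cH}.
\]
By the Christ--Kiselev lemma \cite{CK}, an integral operator bounded from $L^{3/2}_t$ to $L^2_t$ remains bounded after retarded truncation. Sources in $L^1\cH$ are handled by Minkowski's inequality.
\end{proof}

\subsection{Linearization at a slowly varying amplitude}

\begin{lem}\label{model}
Let $\gamma\ge0$, $|\omega(\zeta)|\le M'$, $W=\omega e^{i\gamma|\omega|^2\log(t/T)}$, and
\[
it\p_tq+\tfrac1{2t}q_{\zeta\zeta}+\gamma(2|W|^2q+W^2\bar q)=0,\qquad T\le t\le\Lambda T,\quad\zeta\in\R .
\]
If $T^{-1/2}|\omega'|+T^{-1}|\omega''|\le\delta_0(\gamma,M',\Lambda)$, then $\|q(t)\|_2\le C(\gamma,M')(1+\log(t/T))^2\|q(T)\|_2$.
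\end{lem}

\begin{proof}
Rescale so that $T=1$ and $\|q(1)\|_2=1$.

Suppose first that $\omega$ is constant, and put $\mu=\gamma|\omega|^2$. Remove the phase of $W$ from $q$. The Fourier transforms $q_1,q_2$ of the real and imaginary parts then satisfy
\[
\p_\tau q_1=\lambda q_2,\qquad \p_\tau q_2=(2\mu-\lambda)q_1,\qquad\lambda=\tfrac12\xi^2e^{-\tau}.
\]
While $\lambda\ge4\mu+1$, the quantity $(1-2\mu/\lambda)|q_1|^2+|q_2|^2$ does not increase. Afterwards $\lambda$ is bounded and decays exponentially, so Gronwall's inequality shows that $q_1$ stays bounded and $q_2$ grows at most linearly. Hence $\|q\|_2\le C(1+\tau)$.

In general, let $\Pi$ be a smooth even cutoff to frequencies $|\xi|\lesssim K$. Trivially $\|q\|_2\le C_\Lambda$. Take a partition $\sum\chi_j^2=1$ at scale $\delta_0^{-1/2}$. Then $\chi_j\Pi q$ solves an equation with constant $\omega$, with errors whose $\ell^2_jL^2$ norm is $O_{\Lambda,K}(\delta_0^{1/2})$. So $\|\Pi q\|_2\le C(1+\tau)$ if $\delta_0$ is small. Finally
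\[
\p_\tau\|q\|_2^2=2\gamma\Im\int\bar W^2q^2,\qquad
\p_\tau\Big[e^\tau\!\int\bar W^2q\,\p_\zeta^{-2}(1-\Pi)q\Big]=i\int\bar W^2q\,(1-\Pi)q+O_\Lambda(K^{-1}).
\]
The bracket is $O_\Lambda(K^{-2})$. For large $K$ we get $\|q(\tau)\|_2^2\le2+C\int_0^\tau(1+\tau')\|q\|_2\,d\tau'$, and the claim follows.
\end{proof}

\section{The main nonlinear decomposition}\label{secdec}

\subsection{The boost and the normal form}
Let $X=m^{-1}\int_0^xm$, so that $X'+bX=1$ and $X-x$ is bounded. Define
\[
p=th_x+Xh_t,\qquad \bp=(p,p_t),\qquad\bh=(h,h_t).
\]
Since $L_1\p_x=\p_xL$ and $L_1(Xg)=XLg+2g'-2bXg'$, equation \eqref{h} gives
\begin{equation}\label{p}
p_{tt}-L_1p+p=2\alpha hp+t\alpha'h^2+2bXh_{tx}.
\end{equation}
We will also use
\begin{equation}\label{ids}
th_x=p-Xh_t,\qquad th_{tx}=p_t-h_x-Xh_{tt},\qquad tLh=(\p_x+b)p-h_t-Xh_{tx}.
\end{equation}

We write Shatah's normal form \cite{Sh} in physical space. Let $\mathcal K$ be the bilinear multiplier with symbol $1/\mathcal D$, where $\mathcal D=3+4(\xi_1^2+\xi_1\xi_2+\xi_2^2)$. Define $\bB=(B,B')$ by
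\[
B(\ff,\mathbf g)=\mathcal K(f_1,g_1)+2\mathcal K(\p_xf_1,\p_xg_1)+2\mathcal K(f_2,g_2),\qquad B'=B(\cA_0\ff,\mathbf g)+B(\ff,\cA_0\mathbf g).
\]
If $\omega_j^2=1+\xi_j^2$, then $(2\omega_1\omega_2)^2-(1-2\xi_1\xi_2)^2=\mathcal D$. Testing on plane waves therefore gives
\begin{equation}\label{homol}
\bB(\cA_0\ff,\mathbf g)+\bB(\ff,\cA_0\mathbf g)-\cA_0\bB(\ff,\mathbf g)=(0,f_1g_1).
\end{equation}
The kernel of $\mathcal K$ is a Bessel potential on $\R^2$. It decays exponentially and has an integrable gradient. Moving at most one derivative onto it, we obtain
\begin{equation}\label{kernel}
|\bB(\ff,\mathbf g)|(x)\lesssim\iint\frac{e^{-c(|x_1|+|x_2|)}}{|x_1|+|x_2|}\,|\ff|(x-x_1)\,|\mathbf g|(x-x_2)\,dx_1dx_2 .
\end{equation}

Put $\tilde\bp=\bp-2\alpha\bB(\bh,\bp)$. By \eqref{p} and \eqref{homol},
\begin{equation}\label{ptilde}
\begin{gathered}
(\p_t-\cA_1)\tilde\bp=\cC_\bh\bp+(0,t\alpha'h^2+2bXh_{tx})+\mathbf Q,\\
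\cC_\bh\ff:=-2\alpha\bB(\ff,(0,\alpha h^2))-4\alpha\bB(\bh,(0,\alpha hf_1)),
\end{gathered}
\end{equation}
where
\[
\mathbf Q=2(\cA_1\alpha-\alpha\cA_0)\bB(\bh,\bp)-2\alpha\bB((0,bh_x),\bp)-2\alpha\bB\big(\bh,(0,(bp)_x+t\alpha'h^2+2bXh_{tx})\big).
\]
Every term of $\mathbf Q$ contains a Schwartz coefficient.

\subsection{Modulated plane waves}
Define $\bW[G,\phi]=e^{-i\phi}(G,-i\phi_tG-vG_x)$. Direct computation gives
\begin{equation}\label{WKB}
\begin{aligned}
e^{i\phi}(\p_t-\cA_0)\bW[G,\phi]&=(1,-i\phi_t)\cT G+\big(0,(1-\phi_t^2+\phi_x^2)G\big)\\
&\quad+\big(0,\,2i(\phi_x+v\phi_t)G_x-i(\Box\phi)G-v\cT G_x-\tfrac14G_{xx}\big),\\
e^{i\phi}(\p_t-\cA_0)\big(0,-e^{-i\phi}f\big)&=(f,\,i\phi_tf-f_t).
\end{aligned}
\end{equation}
In view of the last line, we call $f_2-i\phi_tf_1$ the \emph{effective coefficient} of a source $e^{-i\phi}(f_1,f_2)$.

\begin{lem}\label{symbol}
Let $\alpha$ be constant and let $h,p$ be finite sums of free plane waves. Then the components of $\cC_\bh\bp$ with $\phi_t^2-\phi_x^2=1$ have the same effective coefficients as those of
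\[
\big(0,\ 2\alpha^2p\,(\Box+1)^{-1}h^2+4\alpha^2h\,(\Box+1)^{-1}(hp)\big).
\]
\end{lem}

\begin{proof}
Take $h=e^{i(\xi_1x-\omega_1t)}$ free and $g=e^{i(\xi_2x-\omega_2t)}$, and let $\lambda=1+\xi_2^2-\omega_2^2$. The effective coefficient of $\bB(\bh,(0,g))$ is
\[
-\big[1+2\xi_1^2+2\xi_1\xi_2+2\omega_1(\omega_1+\omega_2)\big]/\mathcal D .
\]
If $hg$ is free, then $2\omega_1\omega_2=2\xi_1\xi_2+\lambda-1$. The bracket then equals $\lambda+2+4\xi_1^2+4\xi_1\xi_2$. Squaring the same relation shows that this is $\mathcal D/\lambda$. So the effective coefficient is $-1/\lambda$.
\end{proof}

\subsection{The amplitude}
Let $U=\rho^{1/2}h$ and $w_0=\frac12e^{i\rho}(U+iU_\rho)$, so that $U=2\Re(w_0e^{-i\rho})$. Define
\[
w=w_0+\tfrac12\rho^{-1/2}\alpha\big(w_0^2e^{-i\rho}-2|w_0|^2e^{i\rho}-\tfrac13\bar w_0^2e^{3i\rho}\big),\qquad A(t)=w(t,0).
\]
In hyperbolic coordinates \eqref{h} reads
\[
Dw_0=\tfrac i2e^{i\rho}\big(\mathcal Z+\rho^{1/2}\alpha U^2\big),\qquad
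\mathcal Z:=\frac{Z(mZU)}{m\rho}-\frac U{4\rho}-xb\rho^{1/2}h_\rho .
\]
With $w_1=w_0-\frac13\bar w_0e^{2i\rho}$, it follows that
\begin{equation}\label{Dw}
Dw=\big(\tfrac i2e^{i\rho}+i\rho^{-1/2}\alpha w_1\big)\mathcal Z+i\alpha^2U^2w_1+O(\rho^{-1/2}|w_0|^2).
\end{equation}
The non-oscillating part of $U^2w_1$ is $\frac53|w_0|^2w_0$.

Let $m_\pm,\alpha_\pm$ be the limits at $\pm\infty$, and $\gamma_\pm=\frac53\alpha_\pm^2$. Let $m_0(y)$ and $\gamma(y)$ equal $m_\pm$ and $\gamma_\pm$ for $\pm y>0$. Then
\[
\gamma=\gamma_0+\gamma_1\frac{\sgn y}{m_0},\qquad\gamma_1:=\frac{m_+m_-(\gamma_+-\gamma_-)}{m_++m_-}.
\]
The map $\cU f=f_{\rm even}+f_{\rm odd}/m_0$ is invertible and commutes with $D$. It conjugates $\p_y^2$ to $\mathsf L:=m_0^{-1}\p_ym_0\p_y$.

Fix an even $\varrho\in C_c^\infty(-1,1)$ of integral one. Put $\varrho_K=K\varrho(K\cdot)$ and $S_K=\cU\,(\varrho_K*)\,\cU^{-1}$. For $|y|>1/K$ this is ordinary convolution with $\varrho_K$.

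\section{Bootstrap and basic a priori bounds}\label{secboot}

\subsection{Bootstrap strategy}
Since $H\ge0$, conservation of energy gives a global solution with $\|\bh\|\lesssim\e$. Regularity and weights persist. Fix a small absolute $\delta>0$, and then $N\gg1/\delta$.

The function $\Psi=(\psi/\varphi)'$ solves $(-L_1-3)\Psi=\alpha'$. It is asymptotic to $c_\pm e^{i\sqrt3|x|}$ at $\pm\infty$, with $|c_\pm|=\sqrt3|\beta_\pm|/\varphi_\pm$. Define
\begin{equation}\label{M}
M_\pm^2=\frac1{2\pi\gamma_\pm}\log\Big(1+\frac{\gamma_\pm|c_\pm|^2}{\gamma_0^2}\Big),\qquad M=100(1+M_++M_-),
\end{equation}
by continuity if $\gamma_\pm=0$.

We choose a large time $t_0$. We then set $\eta=C_0\e$, with $C_0=C_0(t_0)$ so large that
\begin{equation}\label{early}
\|\bh(t)\|_{\cH^N}+\|\bp(t)\|\le\eta t_0^{-10}\qquad\text{for }0\le t\le t_0^2 .
\end{equation}
Finally we take $\e$ small.

\emph{Convention.} Implicit constants depend on $V$ and $a$. They do not depend on $t_0$, except in bounds written with an explicit power of $\e$. Thus $\e^2\lesssim\eta$, and a bound by $\eta$ is more precise than a bound by $\e$.

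Let $\lambda_*(t,x)=1+\log^+\big(1/(||s|-v|+t^{-1/2})\big)$. We assume that on $[t_0,T_*]$
\begin{gather}
|\bh|\le t^{-1/2}\min\{M,\ \eta\lambda_*\log t_0\},\tag{H1}\label{H1}\\
\sup_{x_0}\big\||\bp|\big\|_{L^2(|x-x_0|\le\sqrt t)}\le\eta t^{1/4},\qquad\|\bp\|\le\eta t^{1/2},\tag{H2}\label{H2}\\
\|\bE\|_{\sX}\le\eta T^{1/4}\ \text{ on all } I\subset[T,2T]\cap[t_0,T_*],\qquad\bE:=\tilde\bp-\bP .\tag{H3}\label{H3}
\end{gather}
In \eqref{H3} we take $\cA_*=\cA_1$, and $\bP$ is the outgoing wave defined in \S\ref{secP}. Its construction uses only \eqref{H1} and \eqref{H2}.

\begin{prop}\label{boot}
These bounds imply the same bounds with their right sides halved.
\end{prop}

By \eqref{early} they hold for $T_*=t_0^2$. By continuity, the proposition therefore gives them for all times.

\subsection{Sobolev bound}

\begin{lem}\label{sob}
Under \eqref{H1}, $\|\bh(t)\|_{\cH^N}\lesssim\eta t^{1/100}$.
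\end{lem}

\begin{proof}
By \eqref{homol}, $\tilde\bh=\bh-\alpha\bB(\bh,\bh)$ satisfies
\[
(\p_t-\cA)\tilde\bh=-2\alpha\bB(\bh,(0,\alpha h^2))+\big[(\cA\alpha-\alpha\cA_0)\bB(\bh,\bh)-2\alpha\bB(\bh,(0,bh_x))\big].
\]
Moser's inequality and \eqref{kernel} give $\|\bh-\tilde\bh\|_{\cH^N}\lesssim t^{-1/2}\|\bh\|_{\cH^N}$.

Split each kernel in $\bB$ into a $C_c^\infty$ part and a part of $L^1$ norm at most $\mu$. Then the cubic term is bounded in $\cH^N$ by $t^{-1}(C\mu\|\bh\|_{\cH^N}+C_\mu\|\bh\|)$. The bracket is localized, and $\jx^{-1}|\bh|\lesssim\e t^{-1/2}$. Its product with $\jx$ is therefore bounded in $\cH^N$ by $C\e t^{-1/2}\|\jx^{-1}\bh\|_{\cH^N}$.

Apply Lemma \ref{smooth} to $\cA^j\tilde\bh$ for $j\le N$, and absorb the local norms. For $T\le t\le2T$ we obtain
\[
\|\cA^N\tilde\bh(t)\|\le(1+C\mu+C\e)\|\cA^N\tilde\bh(T)\|+C_\mu\eta .
\]
Choose $\mu$ small and iterate.
\end{proof}

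\subsection{The equation for the amplitude}
We use $w$ only where $r\le2t^\delta$. The notation $\lesssim_r$, $O_r$ allows a loss of an absolute power of $r$. Norms in $y$ are then taken over sets where $r$ is comparable to a constant.

Let $\mathfrak e=|Zh|+|\p_{t,x}Zh|$. Since $Zh=p-(X-x)h_t$, \eqref{H2} and Lemma \ref{sob} give $\|\mathfrak e\|_{L^2_y}\lesssim_r\eta$ on unit windows, and $|Zh|\lesssim\eta t^{1/4}$. From $h_\rho=h_t/r+rsZh/t$ we get
\begin{equation}\label{wbound}
|w|\lesssim t^{1/2}|\bh|+O_r(\eta t^{-1/4}),\qquad\text{so that}\quad |w|\lesssim\min(1,\eta\log^2t).
\end{equation}

\begin{lem}\label{amp}
Let $K=K_0t^\beta$ with $|\beta|\le\frac12$ and $1\le K\le t^{1/100}$, and let $S=S_K$. There is a function $W$ such that
\[
W-Sw\qquad\text{and}\qquad iDW+\tfrac12\mathsf LW+S(\gamma|w|^2w)-i[D,S]w
\]
are $O_r(K^C\eta t^{-1/5})$, with $C$ absolute. The same holds for four $y$-derivatives of their images under $\cU^{-1}$. For $|y|\ge2$ the exponent $1/5$ improves to $2/5$.
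\end{lem}

\begin{proof}
Call $R$ \emph{small} if its $L^1_y$ norm on unit windows is $O_r(\eta t^{-1/5})$, and $O_r(\eta t^{-2/5})$ in $|y|\ge1$. Write $f\equiv g$ if $f-g$ is a sum of terms $D^iR$, $D^i\p_yR$, $D^i\p_y(m_0\p_yR)$, with $i\le1$ and $R$ small. We claim that
\begin{equation}\label{weak}
m_0(iDw+\gamma|w|^2w)+\tfrac12\p_y(m_0w_y)\equiv0 .
\end{equation}

A Schwartz function of $x$ has $L^2_y$ norm $O(t^{-1/4})$ and is negligible in $|y|\ge1$. Hence its products with $\mathfrak e$ and $w$ are small, as is $t^{-1/2}(|w|+\mathfrak e+\mathfrak e^2)$. Put $\mathfrak q=\rho^{-1/2}Zw_0$. From the definitions and \eqref{Dw},
\begin{equation}\label{crude}
|\mathfrak q|\lesssim_r\mathfrak e,\qquad|Dw_0|\lesssim_rt^{1/2}(\mathfrak e+|w|),\qquad
\rho^{-1/2}Zw=\mathfrak q+O_r(t^{-1/2}\mathfrak e+|\alpha'||w|).
\end{equation}

Multiply \eqref{Dw} by $m$. The left side is $\equiv m_0Dw$. The last two terms of $\mathcal Z$ and the remainder are small.

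If $P$ is a nonconstant monomial in $w_0,\bar w_0$ and $j\ne0$, then by \eqref{crude}
\begin{equation}\label{osc}
e^{ij\rho}P=D\big(e^{ij\rho}P/(ij\rho)\big)+\text{small}.
\end{equation}
So the cubic term is $\equiv im_0\gamma|w|^2w$.

By \eqref{Zy}, $\rho^{-1/2}Zf\equiv\p_yf$ whenever $|f|\lesssim_r\mathfrak e$. Therefore
\[
\rho^{-3/2}\alpha w_1Z(mZU)=\rho^{-1/2}Z\big(\rho^{-1/2}\alpha w_1mZh\big)-\rho^{-1}Z(\alpha w_1)\,mZh\equiv0 ,
\]
and
\[
e^{i\rho}\rho^{-1}Z(mZU)=\rho^{-1/2}Z\big[m(\mathfrak q+e^{2i\rho}\bar{\mathfrak q})\big]
\equiv\p_y\big[m_0\p_y(w+e^{2i\rho}\bar w_0)\big]\equiv\p_y(m_0w_y).
\]
Here we used $Z\rho=0$, \eqref{Zy}, \eqref{crude} and \eqref{osc}. This proves \eqref{weak}.

Apply $Sm_0^{-1}$ to \eqref{weak}. Its kernel is Lipschitz in the integration variable, and $S\mathsf L=\mathsf LS$. So the error terms take the form $DR_0+R_1$, where $R_0$ and $R_1$ obey the stated bounds. Absorb $R_0$ into $W$.
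\end{proof}

We write $W_1$ for the function obtained with $K=1$. Let $\operatorname{osc}w$ be the oscillation of $w$ on $[y-1,y+1]$. For $|y|\ge2$ the lemma gives
\begin{equation}\label{ode}
|w-W_1|+\big|DW_1-i\gamma|W_1|^2W_1\big|\lesssim_r\operatorname{osc}w+\eta t^{-1/5}.
\end{equation}

\subsection{The outgoing wave}\label{secP}
Let $\chi_0$ be smooth, zero on $(-\infty,10]$ and one on $[20,\infty)$. For a function of time put $g_\Delta(t)=\int g(t-\Delta\sigma)\vartheta(\sigma)d\sigma$, where $\vartheta\in C_c^\infty(0,1)$ has integral one. For $0\le x<vt$ define
\begin{gather*}
k=vt-x,\qquad\Delta=(x+t^{2/3})^{1/2},\qquad\theta=2t-\sqrt3x=\rho\cosh(z-z_0),\qquad w^\sharp=\chi_0(y)W_1,\\
\Gamma(s)=\alpha_+^2\Big(1+\frac2{4\cosh^2(z-z_0)-1}\Big),\qquad
\Theta=\int_0^s\frac{(r\Gamma|w^\sharp|^2)(t,s')}{v-s'}\,ds',\\
G_0=c_+\chi_0(k/\sqrt t)\,(A^2)_\Delta(t-x/v),\qquad G=G_0e^{i\Theta}.
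\end{gather*}
We extend $G$ by zero to $x\geq vt$. Note that $\Gamma(v)=\gamma_+$, and that $k\approx d\sqrt t$ on the support of $G$.

Let $\bh^\sharp=2\Re[\rho^{-1/2}w^\sharp e^{-i\rho}(1,-ir)]$. Evaluate $\cC_{\bh^\sharp}[e^{-i\theta}G(1,-2i)]$ with $\alpha=\alpha_+$ and with amplitudes and phase gradients frozen at $(t,x)$. The result is
\[
\sum_{j=-1}^1e^{-i\phi_j}\bF_j,\qquad\phi_j=\theta+2j\rho .
\]
For $j=-1,0,1$, the vector $\bF_j$ is $\rho^{-1}G$ times a smooth function of $s$, times $(\overline{w^\sharp})^2$, $|w^\sharp|^2$, $(w^\sharp)^2$ respectively. Let $F_j$ be its effective coefficient. The symbol of $\Box+1$ at $\nabla(\theta\pm\rho)$ is $-1\mp2\cosh(z-z_0)$, so Lemma \ref{symbol} gives
\[
F_0=4\Gamma\rho^{-1}|w^\sharp|^2G .
\]
For $j=\pm1$ we have $1-\phi_{j,t}^2+\phi_{j,x}^2=-4(1+j\cosh(z-z_0))$. Let $G_j$ be $F_j$ divided by this quantity.

Let $f_{\pm1}$ be the first component of $\bF_{\pm1}$. Let $f_0$ be the first component of $\bF_0-\frac i4F_0(1,-2i)$, a vector whose effective coefficient is zero. Set
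\[
\bP_+=\chi_0(x)\bW[G,\theta]+\sum_{j=\pm1}\bW[G_j,\phi_j]-\sum_{j=-1}^1(0,e^{-i\phi_j}f_j).
\]
We call the last two sums the \emph{correctors}. Define $\bP_-$ on $x\le0$ by the mirror construction, with $c_-$ and $\alpha_-$.

The functions $\Psi_0=\Psi-\sum_\pm c_\pm\chi_0(\pm x)e^{i\sqrt3|x|}$ and $\Psi_1=(1-L_1)^{-1}\alpha'$ are Schwartz. We finally define
\[
\bP=2\Re\big[\bP_++\bP_-+e^{-2it}(A^2)_{t^{1/3}}(t)\,\Psi_0\,(1,-2i)\big]+2(|A|^2)_{t^{1/3}}(t)\,(\Psi_1,0).
\]
Since $|A|\lesssim\e$, we have
\begin{equation}\label{Pbounds}
|\p_x^jG|\lesssim\e^2\Delta^{-j}\ \ (j\le3),\qquad|\text{correctors}|\lesssim\e^2d^{-2},\qquad|\bP|\lesssim\e^2(\mathbf 1_{|x|\le vt}+\jx^{-10}).
\end{equation}

\subsection{Consequences of the bootstrap assumptions}
From now on we also use \eqref{H3}. By \eqref{kernel}, \eqref{Pbounds} and Lemma \ref{smooth},
\begin{equation}\label{pbounds}
\|\bp-\tilde\bp\|\lesssim\eta,\qquad\|\bp-\bP\|\lesssim\eta t^{1/4},\qquad\|\bp\|_{\rm loc}\lesssim\eta T^{1/2}.
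\end{equation}

\begin{lem}\label{ext}
If $1-x^2/t^2\le t^{-2\delta}$, then $|\bh|\lesssim\eta t^{-2/3}$.
\end{lem}

\begin{proof}
We have $x\p_tZh-t\p_xZh=xh_x-th_t+x^2h_{tt}-t^2h_{xx}$. With \eqref{h} and \eqref{pbounds} this gives
\[
(1-\alpha h)h+(t^2/x^2-1)h_{xx}=O_{L^2}(\eta t^{-3/4})\qquad\text{on }|x|\ge0.9t .
\]
Let $g=\chi(t^{2\delta}(1-x^2/t^2))h$, where $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Then $(1-\alpha h)g+(t^2/x^2-1)g_{xx}$ obeys the same bound. Multiplying by $g$ and integrating, we get
\[
\|g\|_2^2\lesssim t^{-2\delta}\|g_x\|_2^2+\eta t^{-3/4}\|g\|_2 .
\]
By Lemma \ref{sob}, $\|g_x\|_2\lesssim\|g\|_2^{1-1/N}(\eta t^{1/100})^{1/N}$. Since $N\delta\gg1$, it follows that $\|g\|_2\lesssim\eta t^{-3/4}$. Interpolation with Lemma \ref{sob} bounds $h$ and $h_x$. Finally $h_t=(Zh-th_x)/x$.
\end{proof}

\begin{lem}\label{wy}
We have
\begin{equation}\label{wyform}
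w_y=\tfrac12e^{i\rho}\big(1+i\p_\rho-is\rho^{-1}Z\big)p+O_r(\eta t^{-1/5})\quad\text{in }L^2_y .
\end{equation}
In particular $\|w_y\|_{L^2}\lesssim_r\eta$ on unit windows. Moreover $w=w^\circ+O(\e^2/d)$, where $\|w^\circ_y\|_{L^2_y}\lesssim_r\eta$ and $w^\circ(t,0)=A$.
\end{lem}

\begin{proof}
Insert \eqref{Dw} and \eqref{crude} in \eqref{Zy}, and replace $Zh$ by $p$ using Lemma \ref{sob}. Since $\|\cdot\|_{L^2_y}\lesssim_rt^{-1/4}\|\cdot\|_{L^2_x}$, this gives \eqref{wyform}.

By \eqref{Pbounds} and \eqref{pbounds}, up to $O_r(\eta)$ in $L^2_y$, the right side is a sum of terms $e^{i\phi}g$ and their mirror images. Here $\phi=\rho\mp\theta$, and $g$ is $\chi_0(x)G$ or its conjugate, times a smooth function of $s$. On the support of $g$ we have $|\phi_y|\gtrsim d$ and $|\phi_{yy}|\lesssim1$. Define $w-w^\circ$ as the sum of the terms $e^{i\phi}g/(i\phi_y)$. By \eqref{Pbounds}, $\|\p_y(g/\phi_y)\|_{L^2_y}\lesssim\e^2$.
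\end{proof}

\begin{lem}[Time regularity of the source]\label{Areg}
If $0\le\sigma\le\Delta$, $1\le\Delta\le T/2$ and $I\subset[T,2T]\cap[1,T_*]$, then
\[
\|A-A(\cdot-\sigma)\|_{L^2(I)}\lesssim\e\,(1+\Delta^{3/4}T^{-1/4})=:\e\mathfrak b .
\]
\end{lem}

\begin{proof}
For $T\le2t_0$ this follows from \eqref{early}. Otherwise put $R=\Delta^{1/2}$ and $g=e^{it}(h+ih_t)$, so that $A=\frac12t^{1/2}g(t,0)+O(\e t^{-1/2})$. For $|x|\lesssim R$, \eqref{h} and \eqref{ids} give
\begin{equation}\label{gt}
|g_t|=|h_{tt}+h|\lesssim t^{-1}(|\bp|+\e).
\end{equation}

Let $\Xi$ be as in Lemma \ref{smooth}, with total variation $O(1)$. Integration by parts and \eqref{Pbounds} give $\int\bP\,\Xi=O(\e^2(1+Rt^{-1/3}))$. Lemma \ref{smooth} applies to $\bE$. By \eqref{kernel} and \eqref{pbounds}, $\int(\bp-\tilde\bp)\Xi$ is $O(\e R)$ in $L^2_t$. Hence $\|\int\bp\,\Xi\|_{L^2_t}\lesssim\e T^{1/2}\mathfrak b$. By \eqref{ids} and \eqref{gt},
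\begin{equation}\label{Xi}
\Big\|\int h_x\,\Xi\Big\|_{L^2_t}+\Big\|\int h_{tx}\,\Xi\Big\|_{L^2_t}\lesssim\e T^{-1/2}\mathfrak b+\e R^2T^{-1}\lesssim\e T^{-1/2}\mathfrak b .
\end{equation}

Choose a bump $\phi\ge0$ of width $R$ with $\int\phi m=1$. Translate it, by $O(R)$, so that $\int\phi m\,(\int_0^xm^{-1})\,dx=0$. Let $g_R=\int g\phi m$. Then \eqref{Xi} applies to $\Xi=\int_{-\infty}^x\phi m-\mathbf 1_{x>0}$, and gives $\|g(t,0)-g_R\|_{L^2_t}\lesssim\e T^{-1/2}\mathfrak b$. Next,
\[
\p_tg_R=-ie^{it}\int h_x\,m\phi'+i\int\alpha e^{it}h^2\phi m .
\]
By \eqref{Xi} with $\Xi=R^2m\phi'$, the first term is $O(\Delta^{-1}\e T^{-1/2}\mathfrak b)$ in $L^2_t$. In the second, $e^{it}h^2$ is a combination of $e^{-it}g^2$, $e^{it}|g|^2$ and $e^{3it}\bar g^2$. By \eqref{gt} and \eqref{pbounds}, this term equals $\p_tO(\e^2/t)+O_{L^2_t}(\e^2/T)$.

Integrate over $[t-\sigma,t]$ and multiply by $t^{1/2}$. The variation of this last factor contributes $O(\e\Delta T^{-1/2})=O(\e\mathfrak b)$.
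\end{proof}

\section{Weighted estimates part I: the outgoing wave}\label{secw1}

\begin{prop}\label{resid}
On $I\subset[T,2T]\cap[t_0,T_*]$ we have $\|(\p_t-\cA_1-\cC_\bh)\bE\|_\sN\lesssim\eta+\e^2T^{1/4}$.
\end{prop}

\begin{proof}
Put $\mathbf S=(0,\alpha'(2\Re Ae^{-it})^2)$. We show that $(\p_t-\cA_1-\cC_\bh)$ maps both $\tilde\bp$ and $\bP$ to $\mathbf S$, up to acceptable errors. Note that $\|\cC_\bh\|_{\cH\to\cH}\lesssim t^{-1}$. The following errors are acceptable:
\begin{itemize}
\item localized errors whose weighted $L^2_t\cH$ norm is $O(\e^2)$;
\item errors of size $O(\e^2t^{-3/4})$ in $\cH$. These include errors supported in $\sqrt t\le k\le t$ and bounded by
\begin{equation}\label{accept}
\e^2\big(t^{-1/2}k^{-1}+t^{-4/3}\big).
\end{equation}
\end{itemize}

\emph{Step 1: the equation for $\tilde\bp$.} By \eqref{pbounds}, $\cC_\bh(\bp-\tilde\bp)$ is $O(\eta)$ in $L^1\cH$. By \eqref{ids}, \eqref{pbounds} and Lemma \ref{sob}, $(0,2bXh_{tx})$ is $O(\eta)$ in $\sN$. The term $\mathbf Q$ is localized, with norm $O(\e T^{-1/2}\cdot\e T^{1/2})$. So is $t\alpha'(h^2-h(t,0)^2)$, by the first identity in \eqref{ids}. Finally $th(t,0)^2=(2\Re Ae^{-it})^2+O(\e^2t^{-1/2})$.

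\emph{Step 2: the amplitude $G_0$.} Let $\mathfrak o(t,x)$ be the average of $|A^2(t'-\sigma)-A^2(t')|$ over $\sigma\in[0,\Delta]$, where $t'=t-x/v=k/v$. We have $\cT t'=0$ and $\p_{t,x}\Delta=O(\Delta^{-1})$. Differentiated averaging kernels have mean zero. Hence
\[
|\cT G_0|+|\cT\p_xG_0|+|\p_x^2G_0|\lesssim\Delta^{-2}\mathfrak o+\e^2t^{-1}\mathbf 1_{k\approx\sqrt t}.
\]
Lemma \ref{Areg} bounds the $L^1_tL^2_x$ norm of $\Delta^{-2}\mathfrak o$ by
\[
\begin{array}{ll}
\e^2T^{1/6}&\text{on }x\le T^{2/3},\\
\e^2T^{1/4}R^{-1/8}&\text{on }x\approx R,\quad T^{2/3}\le x\le vt/2,\\
\e^2T^{3/8}R^{-1/4}&\text{on }k\approx R,\quad\sqrt t\le k\le vt/2 .
\end{array}
\]
In the first two cases we integrate first in $t$, and in the last case first in $x$. The sum over dyadic $R$ is $O(\e^2T^{1/4})$.

\emph{Step 3: the phase.} By Lemma \ref{wy}, increments of $w$ over distances at most one are $O(1)$ in $L^2_y(|s|\le0.9)$. Therefore $w-w^\sharp$ and $\p_yW_1$ are $O(1)$ in $L^2_y(0\le s\le0.9)$.

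For $y\ge2$ we have $[D,S_1]w=\frac12\p_y((y\varrho)*w)$, and $y\varrho$ has mean zero. Also $S_1(|w|^2w)-|S_1w|^2S_1w$ is quadratic in the increments of $w$, as in \cite{CET}, so it is $O(1)$ in $L^1_y$. Lemma \ref{amp} then gives
\[
D|w^\sharp|^2=\p_yO_{L^\infty}(1)+O_{L^1_y}(1)+O(t^{-2/5}).
\]
Integrating against the weight in $\Theta$, we find $|D\Theta|\lesssim d^{-1}+t^{-1/3}$. Since $t\cT=D+(v-s)\p_s$,
\[
\cT\Theta=\Gamma\rho^{-1}|w^\sharp|^2+O(t^{-1/2}k^{-1}+t^{-4/3}),\qquad|\Theta_x|\lesssim k^{-1},\qquad|\Theta_{xx}|+|\cT\Theta_x|\lesssim t^{-1/2}k^{-1}.
\]
By \eqref{WKB} and Step 2, it follows that $(\p_t-\cA_0)\bW[G,\theta]=\frac i4F_0e^{-i\theta}(1,-2i)$ on $x\geq0$, up to acceptable errors.

\emph{Step 4: the correctors.} The functions $f_j$ and $G_1$ are $O(\e^2/t)$, and each derivative occurring in \eqref{WKB} gains at least $t^{-1/3}$. The same holds for $G_{-1}$ on $x\le vt/2$.

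On $x\ge vt/2$ we have $G_{-1}=O(\e^2t/k^2)$. There $\p_x$ gains $t^{-1/2}$, $\cT$ gains $kt^{-3/2}$, and
\[
\p_x\phi_{-1}+v\p_t\phi_{-1}=-2k/\rho,\qquad\Box\phi_{-1}=O(1/t).
\]
So all remainders in \eqref{WKB} satisfy \eqref{accept}. Consequently $(\p_t-\cA_0)\bP_+=\sum e^{-i\phi_j}\bF_j$, up to acceptable errors and the commutator with $\chi_0(x)$.

\emph{Step 5: the cubic term.} For $0\le s\le0.9$ we have $|\bh-\bh^\sharp|\lesssim t^{-1/2}|w-w^\sharp|+t^{-1}(1+|Zh|)$. This is $O(t^{-1/4})$ in $L^2_x$. By \eqref{kernel}, replacing $\bh$ by $\bh^\sharp$ in $\cC_\bh\bP_+$ costs $O(\e^2t^{-3/4})$ in $\cH$. The action of $\cC_\bh$ on the correctors and on the localized parts of $\bP$ obeys the same bound. Freezing amplitudes and phase gradients costs $O(\e^2t^{-4/3})$ pointwise. Thus $\cC_\bh\bP_+=\sum e^{-i\phi_j}\bF_j$ up to acceptable errors. The same arguments apply to $\bP_-$.

\emph{Step 6: matching at the origin.} The remaining terms come from $\chi_0(\pm x)$, $\cA_1-\cA_0$, $\Psi_0$ and $\Psi_1$. All are localized, and $\Theta=0$ for $|y|\le10$. By Lemma \ref{Areg}, we may replace in them the averages of $A^2$ and $|A|^2$ by $A(t)^2$ and $|A(t)|^2$, and discard the derivatives of these averages. The cost is $O(\e^2)$ in weighted $L^2_t\cH$. What is left is $\mathbf S$, because $(-L_1-3)\Psi=(1-L_1)\Psi_1=\alpha'$.
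\end{proof}

\section{Weighted estimates part II: the linearized flow}\label{secw2}

\begin{prop}\label{flow}
There is $\Lambda=\Lambda(V,a)\geq2$ such that, if $[T,\Lambda T]\subset[t_0,T_*]$, every solution of $(\p_t-\cA_1)\ff=\cC_\bh\ff$ satisfies $\|\ff(\Lambda T)\|\le\Lambda^{1/10}\|\ff(T)\|$.
\end{prop}

\begin{proof}
Let $\ff$ be real and $\|\ff(T)\|=1$, so that $\|\ff\|\le C_\Lambda$. We choose, in this order, $\Lambda$ large, $K$ large, $\mu$ small, $t_0$ large and $\e$ small. Here $o(1)$ denotes quantities made arbitrarily small by the choices following $\Lambda$. Sources which are $o(1)$ in $L^1\cH$ can be discarded. We describe the argument near $x=vt$; the other ray is treated in the same way.

\emph{Step 1: freezing the background.} Let $\omega$ be $W_1(T)$ multiplied by a cutoff to $|\zeta-\zeta_0|\lesssim\mu^3$. Put
\[
w^\flat=\omega e^{i\gamma_+|\omega|^2\log(2\rho/T)},\qquad\bh^\flat=2\Re\big[\rho^{-1/2}w^\flat e^{-i\rho}(1,-2i)\big].
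\]
Where the cutoff equals one, \eqref{ode} and Lemma \ref{wy} give $w-w^\flat=o(1)$. Elsewhere $t^{1/2}|\bh|=o(1)$ by \eqref{H1}. So we may replace $\bh$ by $\bh^\flat$, which is supported in a strip $|x-vt|\lesssim_\Lambda\mu^3T$.

\emph{Step 2: reduction to a potential.} After multiplication by a cutoff in $x/t$ near $v$, $\ff$ solves the flat equation with a source $O_\Lambda(1/T)$ in $\cH$. Split it into the part carried by the waves $e^{\pm i(\xi x-\jxi t)}$ with $|\xi-\sqrt3|\le\mu$, and a remainder.

The group velocities of the remainder differ from $v$ by at least $c\mu$. By Plancherel on the lines $x-vt={\rm const}$, its $L^2$ norm on the strip is $O_\Lambda(\mu T^{1/2})$. It therefore contributes $o(1)$ to the source. The main part is $2\Re[ge^{-i\theta}(1,-2i)]+o(1)$, where $g$ has bounded frequencies and $\|\p_{t,x}g\|_2=o(1)$.

Put $\cV=2\gamma_+(h^\flat)^2$. The derivatives of $w^\flat e^{i(\theta-\rho)}$ are $o(1)$. Hence, up to negligible errors, both $\cC_{\bh^\flat}\ff$ and $(0,\cV f_1)$ are sums of harmonics $e^{\pm i\theta}$ and $e^{\pm3i\theta}$. Their amplitudes are $O_\Lambda(1/T)$ in $L^2$, with derivatives $o(1/T)$.

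Write $h^\flat=2\Re(\mathsf he^{-i\theta})$. By Lemma \ref{symbol}, the effective coefficient of $e^{-i\theta}$ is in both cases
\[
2\alpha_+^2\big(\tfrac{10}3|\mathsf h|^2g+\tfrac53\mathsf h^2\bar g\big).
\]
The third harmonics are not resonant. By \eqref{WKB}, the difference of the two sources is therefore removed, up to $o(1)$ in $L^1\cH$, by a corrector of size $O_\Lambda(1/T)$. It remains to treat the equation
\[
f_{tt}-L_1f+f=\cV f ,
\]
which we may solve on $[T/10,10\Lambda T]$.

\emph{Step 3: the energy flux.} Let $\mathcal E(t)=\|(f,f_t)\|^2$. Since $|\cV|\le C/t$, with $C$ independent of $\Lambda$, the energies at comparable times are comparable.

Use the coordinates $(\rho,z)$ and put $P=\chi(z-z_0)\rho^{1/2}f$, where $\chi\in C_c^\infty(-1,1)$ equals one near $0$. The energy inequality on spacelike arcs gives $\|(P,P_\rho,\rho^{-1}P_z)\|_{L^2_z}^2\lesssim\mathcal E(2\rho)$. With $\mathsf H=-\rho^{-2}\p_z^2$,
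\begin{equation}\label{P}
P_{\rho\rho}+P+\mathsf HP=\cV P+\rho^{-2}(\p_zF'+F''),
\end{equation}
where $F'$, $F''$ and $\rho^{-1}\p_zF'$ are $O_\Lambda(1)$ in $L^2_z$.

We have $\p_t(\mathcal E-\int m\cV f^2)=-\int m\cV_tf^2$. In $\cV_t$ only the derivatives of $e^{\pm2i\rho}$ matter. As the strip is thin, its contribution to $\mathcal E(t)-\mathcal E(T)$ is
\[
\Re\int_{T/2}^{t/2}\!\!\int\mathsf g\,e^{2i\rho}P^2\,dz\,\frac{d\rho}\rho+o(1).
\]
Here $\mathsf g$ is a constant multiple of $r(\overline{w^\flat})^2$. Thus $|\mathsf g|\le C$, and $|\rho\mathsf g_\rho|+T^{-1/2}|\mathsf g_z|+T^{-1}|\mathsf g_{zz}|\le C_\Lambda$.

Let $\Pi$ be a smooth even cutoff to $z$-frequencies $\lesssim K\sqrt T$, and put
\[
J=\rho^{-1}e^{2i\rho}\int\mathsf g\,\big[(P+iP_\rho)\,\mathsf H^{-1}(1-\Pi)(P+iP_\rho)-P(1-\Pi)P\big]dz .
\]
We have $\|\mathsf H^{-1}(1-\Pi)\|\lesssim_\Lambda T/K^2$ and $\|[\mathsf H,\mathsf g]\mathsf H^{-1}(1-\Pi)\|\lesssim_\Lambda1/K$. So $J=o(1)$, and by \eqref{P}
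\[
\rho J_\rho=-4i\int\mathsf g\,e^{2i\rho}P\,(1-\Pi)P\,dz+o(1).
\]
Summing over the two rays,
\begin{equation}\label{flux}
\mathcal E(t)\le2+C\sum_\pm\int_{T/2}^{t/2}\mathcal E(2\rho)^{1/2}\,\|\Pi P\|_2\,\frac{d\rho}\rho .
\end{equation}

\emph{Step 4: low frequencies.} Put $q=\frac12e^{i\rho}\Pi(P+iP_\rho)$. By \eqref{P},
\[
i\rho q_\rho+\tfrac1{2\rho}q_{zz}+\gamma_+\big(2|w^\flat|^2q+(w^\flat)^2\bar q\big)
\]
is $o(1)$ in $L^2$, apart from terms $e^{ij\rho}R_j$ with $j\ne0$ and $\|R_j\|_2+\|\rho\p_\rho R_j\|_2\le C_{\Lambda,K}$. These terms are removed by changing $q$ by $O_{\Lambda,K}(1/T)$. Lemma \ref{model} gives $\|\Pi P\|_2\le C(1+\log\Lambda)^2$. By \eqref{flux}, $\mathcal E(\Lambda T)^{1/2}\le C(1+\log\Lambda)^3$, which is less than $\frac12\Lambda^{1/10}$ for large $\Lambda$.
\end{proof}

Combining Lemma \ref{smooth} with Propositions \ref{resid} and \ref{flow}, we get
\[
\|\bE(\Lambda T)\|\le\Lambda^{1/10}\|\bE(T)\|+C(\eta+\e^2T^{1/4}).
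\]
We iterate, and use $\|\cC_\bh\|\lesssim1/t$ on the last incomplete interval. This gives
\begin{equation}\label{Eimp}
\|\bE\|_\sX\lesssim\eta T^{1/10}+\e^2T^{1/4}.
\end{equation}
For large $t_0$ this improves \eqref{H3}. By \eqref{Pbounds} and \eqref{pbounds} it also improves \eqref{H2}. Moreover \eqref{wyform} now gives $\operatorname{osc}w\lesssim_r\eta t^{-1/10}+\e^2$. Integrating \eqref{ode}, we obtain
\begin{equation}\label{log}
|w(t,\pm\zeta_0)|\lesssim\eta+\e^2\log t .
\end{equation}

\section{Pointwise estimates part I: ordinary rays and the zero frequency}\label{secp1}

\subsection{Ordinary rays}

\begin{lem}\label{ray}
Let $t_1\in[t_0^2,T_*]$, $r(\zeta_1)\le t_1^\delta$, and $R=\sqrt{t_1}\operatorname{dist}(\zeta_1,\{0,\pm\zeta_0\})\ge1$. Then $\operatorname{osc}w\lesssim_r\eta R^{-c}$ at $(t_1,\zeta_1)$, with $c>0$ absolute.
\end{lem}

\begin{proof}
We may assume that $R$ is large. We may also assume $r\le t_1^{\delta/2}$ if $r^C\geq R^c$ whenever $r>t_1^{\delta/2}$; to avoid any such dependence on $\delta$, we note instead that Lemmas \ref{amp} and \ref{wy} and \eqref{wbound} hold, with the same proofs, for $r\le t^{3\delta}$.

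Let $\nu=R^{c_1}$, with $c_1$ a small absolute constant. We work on $t_1/\nu\le t\le t_1$ and take $K=\nu(t_1/t)^{1/2}$ in Lemma \ref{amp}, so that $[D,S]=0$. Let $\chi(\zeta)$ be a cutoff to $|\zeta-\zeta_1|\lesssim\nu^3t_1^{-1/2}$. On its support $d,|y|\gtrsim R/\nu$. So replacing $w$ by $w^\circ$ under $S$ costs $O(\eta/\nu)$ in all the norms used below.

Put $q=\chi W_y$. By Lemma \ref{wy}, $\|q\|_{L^2_y}\lesssim_r\eta$. The commutator of $\chi$ with $\p_y^2$ contributes $O_r(\eta/\nu)$ in $L^2$. Since $w^\circ$ is H\"older continuous of exponent $1/2$, commuting $S$ with a polynomial in $w^\circ,\overline{w^\circ}$ gains $K^{-1/2}$. Hence
\begin{equation}\label{qeq}
\big(iD+\tfrac i2+\tfrac12\p_y^2\big)q+\gamma(2|w|^2q+w^2\bar q)=O_r(\eta\nu^{-1/2})\quad\text{in }L^2_y .
\end{equation}

Without the potential, the $L^2_y$ norm of a homogeneous solution decays like $t^{-1/4}$. If $r\ge3$, the potential is $O(\e^2)$ by \eqref{H1} and \eqref{wbound}. Otherwise, \eqref{ode} shows that on each interval $[T,\Lambda T]$ and on the support of $\chi$, $w$ is within $O_\Lambda(\e)$ of a background admissible in Lemma \ref{model}. We apply that lemma to $t^{1/2}q$, with $\Lambda$ large.

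In both cases the propagator of \eqref{qeq} from $t'$ to $t$ has norm $O((t/t')^{-1/8})$ on $L^2_y$. Therefore $\|q(t_1)\|_2\lesssim_r\eta\nu^{-1/8}$. Finally $|w-W|\lesssim_r\eta\nu^{-1/2}$.
\end{proof}

\subsection{The zero frequency}

\begin{prop}\label{zero}
There are an absolute $c_2>0$, a constant $\kappa$, and a function $\sA(\tau)$, defined for $t_0^2\le t\le T_*$, such that, with $\varsigma=\eta t^{-c_2}$,
\begin{equation}\label{Aode}
|A-\sA|\lesssim|\gamma_1||\sA|^5+\varsigma,\qquad
i\p_\tau\sA+\gamma_0|\sA|^2\sA+\kappa|\sA|^4\sA=O(|\gamma_1||\sA|^7+\varsigma).
\end{equation}
Moreover $|w|\lesssim|\sA|+\varsigma$ for $|y|\le2$. If $\gamma_1=0$ then $\kappa=0$. Otherwise $\Im\kappa>0$.
\end{prop}

\begin{proof}
\emph{Step 1: the localized equation.} Use the construction of Lemma \ref{ray} with $\zeta_1=0$ and $R=\sqrt{t_1}$, and take $c_2=c_1/100$. Put
\[
f=\cU^{-1}w^\circ,\qquad q=\chi\,\p_y\cU^{-1}W,\qquad\cN(f)=\cU^{-1}(\gamma|\cU f|^2\cU f).
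\]
We have $\cN(f)(0\pm)=(\gamma_0\pm\gamma_1)|A|^2A$. Thus $\p_y\cN(f)=\cN'(f)f_y+2\gamma_1|A|^2A\,\delta_{y=0}$. Here $\cN'(f)g$ is real-linear in $g(\pm y)$, with coefficients quadratic in $w^\circ(\pm y)$. As before,
\begin{equation}\label{q0}
\big(iD+\tfrac i2+\tfrac12\p_y^2\big)q+\cN'(f)q+2\gamma_1|A|^2A\,\varrho_K=O(\eta\nu^{-1/2})\quad\text{in }L^2+L^1 .
\end{equation}
The $L^1$ error is the commutator on $|y|\le1/K$, estimated by Cauchy--Schwarz.

The first operator in \eqref{q0} is conjugate to the free Schr\"odinger operator in the variables $(-1/t,\zeta)$. On unit intervals of $\tau$, the Strichartz estimate from $L^{4/3}_\tau L^1_y$ to $L^\infty_\tau L^2_y$ therefore handles sources in $L^1$. Since $\cN'(f)=O(\e^2)$, the propagator decays at least like $e^{-\tau/8}$. Define
\[
\fa(\tau)=\varsigma+\sup_{1\le\tau'\le\tau}e^{-c_2(\tau-\tau')}|A(e^{\tau'})| .
\]
Then on the last two thirds of our interval of $\tau$ we have
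\[
\|q\|_2\lesssim\mathfrak d:=|\gamma_1|\fa^3+\varsigma .
\]
Consequently $|w^\circ-A|\lesssim\min(1,\jy^{1/2}\mathfrak d)$ on the support of $\chi$. On that set it follows that
\begin{equation}\label{coef}
\big\||w^\circ|^2\jy^{-1}\big\|_2\lesssim\fa^2+\varsigma,\qquad\int\frac{|w^\circ-A|(|w^\circ|+|A|)}{\jy^2}\,dy\lesssim\fa^4+\varsigma .
\end{equation}

\emph{Step 2: the neutral mode.} Let
\[
F(y)=e^{-iy^2/2}\int_y^\infty e^{i\sigma^2/2}d\sigma,\qquad\mathsf F(y)=\frac{\sgn y}{2F(0)}e^{iy^2/2}F(|y|).
\]
For $y\ge0$ we have $F'=-iyF-1$, $|F|\lesssim\jy^{-1}$ and $|F'|\lesssim\jy^{-2}$. Also $\mathsf F'=\delta_{y=0}-e^{iy^2/2}/(2F(0))$. Define
\[
\sA_1=\cU^{-1}W(0)+\int\mathsf Fq\,dy .
\]
Integration by parts gives $\int\mathsf F\,\p_y(\frac i2yq+\frac12q_y)=-\frac12q_y(0)$. So the linear terms cancel in $\p_\tau\sA_1$. Since $\varrho_K$ is even, we obtain
\begin{equation}\label{A1}
i\p_\tau\sA_1+\gamma_0|A|^2A+\int\mathsf F\,\cN'(f)q\,dy=O(\varsigma).
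\end{equation}
By \eqref{coef}, both $\p_\tau\sA_1$ and $\sA_1-A$ are $O(\fa^3+\varsigma)$.

\emph{Step 3: the next order.} The even function $F_*=2F(|y|)$ satisfies $\frac i2(yF_*)'+\frac12F_*''=-2\delta_{y=0}$. Write
\[
q=\gamma_1|\sA_1|^2\sA_1\,\chi\,(\varrho_K*F_*)+q_1 .
\]
By \eqref{q0}, \eqref{coef} and Step 2, $q_1$ solves the same linear equation with a source $O(|\gamma_1|\fa^5+\varsigma)$ in $L^2+L^1$. Hence $\|q_1\|_2\lesssim|\gamma_1|\fa^5+\varsigma$ on the last third of the interval. Since $\mathsf F$ is odd, $\sA_1-A$ obeys the same bound.

Insert this decomposition in \eqref{A1}. By \eqref{coef}, we may discard $q_1$ and replace $f$ and $A$ by $\sA_1$, at the cost $O(|\gamma_1|\fa^7+\varsigma)$. For $y>0$, the even part of $\cU^{-1}g$ is $(m_+g(y)+m_-g(-y))/(m_++m_-)$. We thus obtain \eqref{Aode} for $\sA_1$, with $\fa$ in place of $|\sA|$ in the errors, and with
\[
\kappa=\frac{2\gamma_1^2}{m_+m_-}\cdot\frac{2I_1+I_2}{F(0)},\qquad I_1=\int_0^\infty e^{iy^2/2}F^2dy,\qquad I_2=\int_0^\infty e^{iy^2/2}|F|^2dy .
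\]

Up to $O(\varsigma)$, $\sA_1$ equals $A+\int_{|\zeta|\le\zeta_0/2}\mathsf Ff_y\,dy$, which does not depend on $t_1$. We may therefore glue the functions obtained for $t_1=\min(e^j,T_*)$ by a partition of unity in $\tau$. This defines $\sA$. Integrating $|\p_\tau\sA|\lesssim\fa^3+\varsigma$ in the definition of $\fa$ gives $\fa\lesssim|\sA|+\varsigma+\e^2\fa$. Hence $\fa\lesssim|\sA|+\varsigma$, and the stated estimates follow.

\emph{Step 4: the sign.} We have
\[
F(y)=e^{i\pi/4}\int_0^\infty\exp\big(-\tfrac12\sigma^2+ie^{i\pi/4}y\sigma\big)d\sigma,\qquad F(0)=e^{i\pi/4}\sqrt{\pi/2}.
\]
In the sector $0\le\arg y\le\pi/4$, $F(y)$ is $O(\jy^{-1})$ and $\overline{F(\bar y)}$ is bounded. We may therefore rotate the contours in $I_1$ and $I_2$ to $\arg y=\pi/4$. This gives
\begin{gather*}
e^{-3i\pi/4}I_1=\int_{\R_+^3}e^{-(x_1+x_2+x_3)^2/2+x_2x_3}dx>\int_{\R_+^3}e^{-(x_1+x_2+x_3)^2/2}dx=\tfrac12\sqrt{\pi/2},\\
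|I_2|\le\int_{\R_+^3}e^{-(x_1+x_2)^2/2-x_3^2/2}dx=\sqrt{\pi/2}.
\end{gather*}
Thus $\Im(2I_1/F(0))>1\ge|I_2/F(0)|$.
\end{proof}

By \eqref{Aode}, $\p_\tau|\sA|\le-\frac12(\Im\kappa)|\sA|^5+C\varsigma$. Therefore
\begin{equation}\label{Abounds}
|A|+|\sA|\lesssim\eta,\qquad\int\big(\big|\p_\tau|\sA|\big|+|\gamma_1||\sA|^5\big)d\tau\lesssim\eta .
\end{equation}

\section{Pointwise estimates part II: the resonant rays}\label{secp2}

We treat the ray $x=vt$. In this section $\gamma=\gamma_+$, the variable $y$ is recentered as $y=\sqrt t(\zeta-\zeta_0)$, and $o(1)$ refers to $\e\to0$, uniformly in time. Let $\tau_*=\lceil\e^{-1/2}\rceil$. By \eqref{log}, $w(t,\zeta_0)=o(1)$ for $\tau\le\tau_*$. We assume that $\tau_*\le\log T_*$.

\subsection{A rotating vector}
Given a complex one-form $\Omega$ and a real one-form $\Omega_0$, consider the transport equations for $(n,\Phi)\in\R\times\mathbb C$,
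\begin{equation}\label{frame}
d\Phi=n\,\Omega+i\Phi\,\Omega_0,\qquad dn=-\gamma\Re(\Phi\bar\Omega),\qquad n^2+\gamma|\Phi|^2=1 .
\end{equation}
If $\gamma>0$, transport along a path is a rotation of the vector $(n,\sqrt\gamma\,\Phi)$. If $\gamma=0$ we take $n=1$, and transport is an isometry of the plane. In both cases errors add up without amplification.

Let $(n_*,\Phi_*)(\sigma)$ solve \eqref{frame} with
\begin{equation}\label{star}
\Omega=2ic_+\sA(\sigma)^2d\sigma,\qquad\Omega_0=0,\qquad(n_*,\Phi_*)(\tau_*/3)=(1,0).
\end{equation}
Define $\mathcal M=-\frac1{2\pi\gamma}\log\frac{1+n_*}2$ if $\gamma>0$, and $\mathcal M=\frac1{8\pi}|\Phi_*|^2$ if $\gamma=0$.

\begin{lem}\label{top}
We have $\mathcal M\le M_+^2+o(1)$. If $T_*=\infty$ and $|\sA(\sigma)|\ge e^{-c_2\sigma/2}$ for some $\sigma\ge\tau_*/3$, then $\limsup_{\sigma\to\infty}\mathcal M=M_+^2+o(1)$.
\end{lem}

\begin{proof}
Let $\sigma_1\ge\tau_*/3$ be the first time at which $|\sA|\ge e^{-c_2\sigma/2}$. Until then, $(n_*,\Phi_*)=(1,0)+o(1)$. By \eqref{Aode} the inequality persists after $\sigma_1$, and
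\[
\p_\sigma\arg\sA=\gamma_*|\sA|^2+O(|\gamma_1||\sA|^6+e^{-c_2\sigma/2}),\qquad\gamma_*:=\gamma_0+(\Re\kappa)|\sA|^2 .
\]
By \eqref{Abounds}, the integral of the error and the total variation of $\gamma_*$ are $o(1)$.

Put $\Phi_1=e^{-2i\arg\sA}\Phi_*$ and use $\int|\sA|^2d\sigma$ as time. Up to errors whose integral is $o(1)\sup|\Phi_1|$,
\[
\dot\Phi_1=2i(c_+n_*-\gamma_*\Phi_1),\qquad\dot n_*=-2\gamma\Im(\bar c_+\Phi_1).
\]

Let $\gamma>0$. Then $\gamma_*n_*+\gamma\Re(\bar c_+\Phi_1)$ changes by $o(1)$ in total. Hence
\[
\gamma_0(1-n_*)\le\sqrt\gamma\,|c_+|\sqrt{1-n_*^2}+o(1).
\]
Since $\gamma_0>0$, this gives $2/(1+n_*)\le1+\gamma|c_+|^2/\gamma_0^2+o(1)$.

If $\gamma=0$, then $|\Phi_1-c_+/\gamma_*|$ changes by $o(1)$, so $|\Phi_*|\le2|c_+|/\gamma_0+o(1)$. This proves the upper bound in both cases.

For the second claim, note that $\int^\infty|\sA|^2d\sigma=\infty$. Otherwise \eqref{Aode} would make $\log|\sA|$ converge, which is a contradiction. On bounded intervals of the new time, the motion is within $o(1)$ of a uniform rotation along the circle through $(1,0)$ on which the above quantity is constant. So it passes infinitely often within $o(1)$ of the point where equality holds.
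\end{proof}

\subsection{The Lax pair}
For a function $W(\tau,y)$ consider \eqref{frame} with
\begin{equation}\label{Lax}
\Omega=e^{iy^2/2}(2W\,dy+iW_y\,d\tau),\qquad\Omega_0=\gamma|W|^2d\tau .
\end{equation}
Cross-differentiation shows that the only nonzero component of the curvature is
\begin{equation}\label{curv}
-2ie^{iy^2/2}\big(iW_\tau+\tfrac i2yW_y+\tfrac12W_{yy}+\gamma|W|^2W\big).
\end{equation}

We use the Landau--Zener formula \cite{Ze}, which is also the formula for the corner angle of a self-similar vortex filament \cite{GRV}. It states that if $W$ is constant, $\gamma>0$, and $(n,\Phi)\to(1,0)$ as $y\to+\infty$, then transport in $y$ gives
\begin{equation}\label{LZ}
n(-\infty)=2e^{-2\pi\gamma|W|^2}-1 .
\end{equation}
For $\gamma=0$, the Fresnel integral gives $|\Phi(-\infty)|^2=8\pi|W|^2$.

\begin{prop}\label{res}
For $\tau_*\le\tau\le\log T_*$ we have $|w(t,\zeta_0)|^2=\mathcal M(\tau/2)+o(1)$.
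\end{prop}

\begin{proof}
\emph{Step 1: approximate flatness.} Take $K=t^{4\delta}$ in Lemma \ref{amp}, and work in the region $\tau\ge\tau_*$, $|y|\le3t^\delta$. By Lemmas \ref{amp} and \ref{wy}, \eqref{curv} is $O(t^{-3\delta})$ in $L^1_y$. Its integral over the region is therefore $o(1)$. Since transport is isometric, the holonomy around any simple closed curve in the region is the identity up to $o(1)$.

\emph{Step 2: the form of $W_y$.} We have $\rho-\theta=-\frac12y^2+O(|y|^3t^{-1/2})$. At $z=z_0$ we have $\theta_\rho=1$ and $Z\theta=0$. So \eqref{wyform}, \eqref{Pbounds} and \eqref{pbounds} give $W_y=e^{-iy^2/2}G+O_{L^2}(1)$. The mollification changes the first term only by $O(t^{3\delta/2}/K)$ in $L^2$.

For $y<0$ put
\[
\sigma=\tfrac12\tau+\log\big(2^{-3/2}|y|/v\big),\qquad\text{so that}\quad\log(t-x/v)=\sigma+O(|y|t^{-1/2}).
\]
By \eqref{Aode}, for $|y|\ge1$,
\begin{equation}\label{Wy}
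e^{iy^2/2}W_y=\mathbf 1_{y<0}\big[c_+e^{i\Theta}\sA(\sigma)^2+O(\mathfrak m(\sigma))\big]+E,\qquad\|E\|_{L^2_y}+\|W-w^\sharp\|_{L^2_y}\lesssim1 .
\end{equation}
Here $\mathfrak m=|\gamma_1||\sA|^6+\e^2e^{-c_2\sigma}$, whose integral is $o(1)$ by \eqref{Abounds}. The definition of $\Theta$ and Step 3 of Proposition \ref{resid} give, for $y\le-1$,
\begin{equation}\label{dTheta}
\p_y\Theta=-2\gamma|w^\sharp|^2/y+O(y^{-2}),\qquad\p_\tau\Theta=\gamma|w^\sharp|^2+O(|y|^{-1}).
\end{equation}

\emph{Step 3: transport away from the center.} Consider a segment on which $\tau$ is constant and $|y|\ge R\ge1$. Set
\[
\Phi'=\Phi+2ie^{iy^2/2}Wn/y,\qquad n'=n+2\gamma\Re(ie^{-iy^2/2}\bar W\Phi)/y .
\]
Then $(n',\Phi')$ solves the differential equations in \eqref{frame} with
\[
\Omega=2ie^{iy^2/2}W_y\frac{dy}y,\qquad\Omega_0=-2\gamma|W|^2\frac{dy}y,
\]
up to $O(y^{-2}(1+|W_y|))$ and the term $-2i\gamma e^{iy^2}W^2\bar\Phi/y$. One integration by parts shows that this term contributes $O(1/R)$.

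Now use \eqref{Wy} and \eqref{dTheta}. On $y<0$ the pair $(n,e^{-i\Theta}\Phi)$ is transported by the forms \eqref{star}, with total error $O(R^{-1/2}+\int\mathfrak m\,|d\sigma|)$. On $y>0$ the point $(1,0)$ is preserved up to $O(R^{-1/2})$.

Next consider segments on which $y$ is constant. For each integer $j\ge\tau_*$, \eqref{Wy} and Chebyshev's inequality provide $y_j\in[e^{\delta j},2e^{\delta j}]$ such that
\[
\int_j^{\min(j+1,\log T_*)}\big(|E|+|W-w^\sharp|\big)(\tau,\pm y_j)\,d\tau\lesssim e^{-\delta j/2}.
\]
On these segments $d\sigma=d\tau/2$. So \eqref{Lax}, \eqref{Wy} and \eqref{dTheta} give the same two conclusions, with $R=y_j$.

\emph{Step 4: a closed circuit.} Fix a large $R$, independent of $\e$. Start from $(1,0)$ at the point $(\tau_*,0)$. Since $W(\tau_*,y)=o(1)$ for $|y|\le R$, transport to $(\tau_*,\pm R)$ changes it by $o(1)$. Continue to $(\tau_*,\pm y_{\tau_*})$, climb the staircase formed by the segments $y=\pm y_j$ up to time $\tau$, and return to $(\tau,\pm R)$.

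The errors in Step 3 are summable, and each value of $\sigma$ is covered a bounded number of times. Also $(n_*,\Phi_*)$ moves by $o(1)$ on intervals of length $O(\tau_*)$. Up to $O(R^{-1/2})+o(1)$, we therefore arrive at
\[
(1,0)\ \text{ at }(\tau,R),\qquad\big(n_*(\tau/2),\,e^{i\Theta}\Phi_*(\tau/2)\big)\ \text{ at }(\tau,-R).
\]

By Step 1, transport from $(\tau,R)$ to $(\tau,-R)$ maps the first vector to the second, up to the same error. On this segment $W=w(t,\zeta_0)+o(1)$ by Lemma \ref{wy}, and $w$ is bounded by \eqref{wbound}. For constant $W$, the change of variables in Step 3 shows that \eqref{LZ} holds on $[-R,R]$ with error $O(1/R)$.

Let $\e\to0$ and then $R\to\infty$. For $\gamma>0$ we get $n_*(\tau/2)=2e^{-2\pi\gamma|w(t,\zeta_0)|^2}-1+o(1)$. This is the claim, because $w$ is bounded. The case $\gamma=0$ is the same, with the Fresnel integral in place of \eqref{LZ}.
\end{proof}

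\section{Proof of the main results}\label{secend}

\begin{proof}[Proof of Proposition \ref{boot}]
In view of \eqref{Eimp}, only \eqref{H1} remains to be improved. By \eqref{early} and Lemma \ref{ext}, we may assume $t\ge t_0^2$ and $r\le t^\delta$.

On the three special rays, \eqref{Abounds}, \eqref{log}, Lemma \ref{top} and Proposition \ref{res} give
\begin{equation}\label{three}
|w(t,0)|\lesssim\eta,\qquad|w(t,\pm\zeta_0)|\le\min\big\{C(\eta+\e^2\log t),\ M_\pm+o(1)\big\}.
\end{equation}
By Lemma \ref{wy}, these bounds extend to unit windows around the rays, up to $O(\eta)$.

For any other $\zeta$, let $\delta_\zeta=\operatorname{dist}(\zeta,\{0,\pm\zeta_0\})$ and $t_\zeta=\max(t_0^2,4\delta_\zeta^{-2},r^{1/\delta})$. By Lemma \ref{ray} and \eqref{ode}, for $t\ge t_\zeta$,
\[
|w(t,\zeta)|\le|w(t_\zeta,\zeta)|+O_r\big(\eta(t_\zeta\delta_\zeta^2)^{-c}\big)\le|w(t_\zeta,\zeta)|+C\eta r^{-2},
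\]
provided $\delta$ is small. The value at $t_\zeta$ is controlled by \eqref{early}, by \eqref{three}, or by Lemma \ref{ext} and \eqref{wbound}, according to which term realizes the maximum. We obtain
\begin{equation}\label{final}
|w|\lesssim r^{-2}(\eta+\e^2\lambda_*),\qquad|w|\le\max(M_+,M_-)+o(1).
\end{equation}
Expressing $h_t$ and $h_x$ through $h_\rho$ and $Zh$ gives
\[
|\bh|\le2(1+2r)\rho^{-1/2}|w|+O_r(\eta t^{-3/4}).
\]
With \eqref{final} and the choice of $M$ in \eqref{M}, this improves \eqref{H1} when $t_0$ is large and $\e$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The time $t_0$ is now fixed, so $\eta\approx\e$, and all estimates hold with $T_*=\infty$.

Part (i) follows from \eqref{H1}, \eqref{final} and Lemma \ref{ext}.

For (ii), Lemma \ref{ray} and \eqref{ode} give $DW_1=i\gamma|W_1|^2W_1+O_s(\e t^{-c})$ along the ray. So $|W_1|$ converges at the rate $t^{-c}$. Then $W_1=w_\infty e^{i\gamma|w_\infty|^2\tau}+O_s(\e t^{-c})$ for some $w_\infty$. Take $u_\infty=\varphi_\pm w_\infty$.

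In (iii) we have $\gamma_1\ne0$. Integrating $\p_\tau|\sA|\le-\frac12(\Im\kappa)|\sA|^5+C\varsigma$ over $[\tau/2,\tau]$ gives $|\sA|\lesssim\e(1+\e^4\tau)^{-1/4}$. We conclude by Proposition \ref{zero}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
The distorted plane waves of $H$ tend to nonzero real multiples of $\varphi$ as $\xi\to0\pm$; see \cite[Section 3.2]{GP}. By stationary phase, the modulus of the amplitude at $x=0$ of the linear solution with data $(f_0,f_1)$ tends to a positive multiple of $|\int\varphi(f_0+if_1)|$. Hence there is $c'>0$ such that, for every large fixed $\tau_1$ and all small enough $\e$, we have $|\sA(\tau_1)|\ge c'\e$.

Choose $\tau_1$ so large that $\varsigma(\tau_1)\ll c'\e$. Then \eqref{Aode} gives $|\sA(\tau)|\ge c'\e e^{-c_2(\tau-\tau_1)/4}$ for $\tau\ge\tau_1$. So the second part of Lemma \ref{top} applies, and Proposition \ref{res} yields
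\[
\limsup_{t\to\infty}|w(t,\pm\zeta_0)|^2=M_\pm^2+o(1).
\]
On these rays $\rho=t/2$. By \eqref{ode}, $w$ changes by $o(1)$ during one period of $e^{-i\rho}$. Therefore
\[
\limsup_{t\to\infty}t\,|u_\e(t,\pm vt)|^2=8\varphi_\pm^2M_\pm^2+o(1).
\]
This is the stated value, since $\gamma_\pm=\frac53\ell_\pm^2\varphi_\pm^2$ and $\gamma_\pm|c_\pm|^2=5\ell_\pm^2|\beta_\pm|^2$.

If $\beta_+=\beta_-=0$, then $G=0$ and $w=w^\circ$. The proof of Lemma \ref{ray} then applies with $\{0\}$ in place of $\{0,\pm\zeta_0\}$, and \eqref{final} becomes $|w|\lesssim\eta r^{-2}$.
\end{proof}

\end{document}
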